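\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\title[The Goldman--Wiegold question over local fields]{The Goldman--Wiegold Question for Simple Groups over Local Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{question}{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
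\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\spr}{sp}
\DeclareMathOperator{\Ell}{Ell}
\DeclareMathOperator{\Hyp}{Hyp}

\begin{document}

\begin{abstract}
Let $A$ be a simple algebraic group over a local field $K$ of any characteristic, topologically generated by $d$ elements, and let $k>d$. We show that $\Aut(F_k)$ acts ergodically on the homomorphisms $F_k\to A$ with dense image in exactly three cases:
\begin{itemize}
\item $A$ is compact,
\item $K$ is non-Archimedean and $A$ has rank one,
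\item $A$ is $\SL_2(\R)$ or $\PSL_2(\R)$, and $k$ is odd.
\end{itemize}
The second case extends Glasner's theorem on $\PSL_2(K)$, $\operatorname{char}K\neq2$, as far as it can go. In every non-Archimedean simple group of higher rank we construct dense primitive stable representations. In the third case we show that almost every representation is Schottky or redundant, which is Lubotzky's conjecture for $\SL_2(\R)$ and odd $k$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Generic dense subgroups}
Let $A$ be a second countable locally compact group, and let $d(A)$ be the least number of elements that generate it topologically. A basis $x_1,\dots,x_k$ of the free group $F_k$ identifies $\Hom(F_k,A)$ with $A^k$, and ``almost every'' will refer to Haar measure on $A^k$. Put
$$D_{k,A}=\{\rho\in\Hom(F_k,A)\mid\overline{\rho(F_k)}=A\}.$$
The group $\Aut(F_k)$ acts on $D_{k,A}$ by pre-composition, without changing the image of $\rho$. So if this action is ergodic, measurable properties of $k$-generated dense subgroups obey a zero-one law.

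\subsection{The Goldman--Wiegold question}
The following problem was given this name in \cite{Gla}.

\begin{question}
Given $A$ and $k>d(A)$, is the action of $\Aut(F_k)$ on $D_{k,A}$ ergodic?
\end{question}

Glasner \cite{Gla} proved that it is when $A=\PSL_2(K)$, with $K$ a non-Archimedean local field of characteristic $\neq2$, and when $A$ is the group of type preserving automorphisms of a regular tree. The question is tied to redundancy. A representation is \emph{redundant} if some proper free factor of $F_k$ already has dense image.

\subsection{The main theorem}
We answer the question for all simple groups over all local fields and all $k>d(A)$.

\begin{theorem}[Main theorem]\label{thm:main}
Let $K$ be a local field, $\G$ a simply connected, absolutely almost simple $K$-group, and $A=\G(K)/Z$ for a central subgroup $Z$. Let $k>d(A)$. The action of $\Aut(F_k)$ on $D_{k,A}$ is ergodic if and only if one of the following holds:
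\begin{enumerate}
\item $A$ is compact;
\item $K$ is non-Archimedean and $\rk_K\G=1$;
\item $K=\R$, $\G=\SL_2$ and $k$ is odd.
\end{enumerate}
\end{theorem}

If $A$ is not compact then $d(A)=2$, so the condition on $k$ reads $k\ge3$. Case (2) includes $\PSL_2(K)$ in characteristic $2$. The failure of ergodicity in higher rank comes from the next theorem. Here $\spr$ denotes the spectral radius, and an element of $F_k$ is \emph{primitive} if it belongs to some basis.

\begin{theorem}\label{thm:higher}
Let $K$ be non-Archimedean, $\rk_K\G\ge2$ and $k\ge3$. There are a non-empty open set $\Uc\subset\Hom(F_k,A)$, an exterior power $\pi$ of the adjoint representation and a constant $c>0$ such that almost every $\rho\in\Uc$ has dense image, while
$$\spr(\pi\rho(u))\ge e^{c|u|}$$
for every $\rho\in\Uc$ and every cyclically reduced primitive word $u$. In particular no $\rho\in\Uc$ is redundant.
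\end{theorem}

This cannot happen in rank one, where every dense representation sends some primitive element to an elliptic one.

\subsection{The Archimedean case}
Minsky \cite{Min} proved that the action is not ergodic for $A=\PSL_2(\C)$. He found dense \emph{primitive stable} representations, that is, ones which map the axes of primitive elements to uniform quasi-geodesics. For even $k$ such examples exist in $\PSL_2(\R)$, near the holonomy of a surface with one cusp. For odd $k$ that surface is non-orientable, and its holonomy lies only in $\PGL_2(\R)$. This obstruction turns out to be essential.

\begin{theorem}\label{thm:odd}
Let $k\ge3$ be odd and let $\rho:F_k\to\PSL_2(\R)$ be a homomorphism. If the restriction of $\rho$ to every proper free factor is discrete and faithful, then $\rho$ is discrete and faithful.
\end{theorem}

\begin{corollary}\label{cor:odd}
For odd $k\ge3$, every faithful dense representation of $F_k$ in $\SL_2(\R)$ or $\PSL_2(\R)$ is redundant, and almost every representation is Schottky or redundant.
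\end{corollary}

Lubotzky conjectured that almost every representation is primitive stable or redundant, and \cite[\S3]{Gel24} records this as open even for $\SL_2(\R)$. The corollary proves it for this group when $k$ is odd. We do not settle it for even $k$. Note also that \cite{Gla} quotes Minsky's theorem for $\PSL_2(\R)$ and all $k\ge3$. That statement, and the corollary drawn from it there, hold over $\R$ only for even $k$.

\subsection{History}
For finite simple groups the question is Wiegold's conjecture; see the surveys \cite{Lub,Gel24}. Case (1) of Theorem~\ref{thm:main} is not new. It is due to Goldman \cite{Gol} for $\SU(2)$ and to Gelander \cite{Gel08} for compact connected Lie groups, and over non-Archimedean fields it follows from Dunwoody's theorem on solvable groups \cite{Dun}. For compact Lie groups and large $k$, orbit closures and invariant measures were recently classified in \cite{CDM}.

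The closest general result is due to Gelander and Minsky \cite{GM}. They proved ergodicity on the set of redundant representations in $\G(K)$, assuming in positive characteristic that the adjoint representation is irreducible. This left open whether almost every dense representation is redundant. Under their assumption, case (2) follows from their work together with Glasner's argument, so our contribution to that case is to remove the assumption. Glasner and Levinson-Sela \cite{GL} recently showed that for $k\geq3$ every dense representation in $\PSL_2(\Q_p)$ with torsion-free image is redundant.

The idea of obstructing ergodicity by primitive stability and Whitehead's lemma is Minsky's, and the negative Archimedean cases of Theorem~\ref{thm:main} are a routine extension of his example. Primitive stability in higher rank real groups is studied in \cite{KK,KTZ,Wan}. The proof of Theorem~\ref{thm:odd} uses shortest carrier graphs, as in White \cite{Whi}. It is close in spirit to Markowitz's discreteness algorithm for subgroups of $\SL_2(\R)$ \cite{Mark}.

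\section{Notation and preliminary results}

\subsection{Notation}
The absolute value on a non-Archimedean $K$ is the normalized one, and $\Oc$ is the ring of integers. A vector space $V$ carries a Euclidean norm over $\R$, and the maximum norm in some basis over a non-Archimedean field. For $M\in\GL(V)$ put $\gap(M)=\|\wedge^2M\|/\|M\|^2$. By the Cartan decomposition,
\begin{equation}\label{eq:cartan}
M=c\,(v\otimes f+R),\qquad |c|=\|M\|,\quad \|R\|=\gap(M),
\end{equation}
with unit vectors $v\in V$ and $f\in V^*$. To \emph{normalize} a vector or an operator is to rescale it to norm one.

We write $\Lc$ for the set of all subwords of powers of cyclically reduced primitive words in $F_k$.

\subsection{Words that primitive elements avoid}
The Whitehead graph of a cyclically reduced word has the $2k$ letters as vertices, and an edge joining $x^{-1}$ to $y$ for each cyclic subword $xy$. Whitehead's lemma says that the graph of a primitive word is disconnected or has a cut vertex \cite{Wh}; see also \cite[\S4]{Min}. For $k\ge3$ put
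$$z=x_k,\qquad \Phi=\langle x_1,\dots,x_{k-1}\rangle,\qquad g=x_1^2x_2^2\cdots x_{k-1}^2x_1 .$$
The word $g$ is cyclically reduced and is not a proper power.

\begin{lemma}\label{lem:block}
No word of $\Lc$ contains $z^{\eps}g^nz^{-\eps}$ with $\eps=\pm1$ and $n\neq0$.
\end{lemma}

\begin{proof}
By symmetry we may take $\eps=1$ and $n>0$. Let $u$ be a shortest cyclically reduced primitive word having $zg^nz^{-1}$ as a cyclic subword. Its Whitehead graph contains the cycle $x_1,x_1^{-1},x_2,\dots,x_{k-1}^{-1}$, and $z^{-1}$ is joined to both $x_1$ and $x_1^{-1}$. So the graph on the vertices other than $z$ is $2$-connected. By Whitehead's lemma $z$ has exactly one neighbour $y$.

Thus every $z$ in $u$ is preceded by $y^{-1}$, and every $z^{-1}$ is followed by $y$. Since $u$ is reduced and is not a power of $z$, the letter $y$ lies in $\Phi$. The automorphism that fixes $\Phi$ and sends $z$ to $yz$ deletes these letters $y^{\pm1}$ and changes nothing else. The resulting cyclic word is reduced, primitive and shorter, and it still contains $zg^nz^{-1}$. This is a contradiction.
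\end{proof}

\subsection{Domination along primitive words}
\begin{definition}
A representation $\rho:F_k\to\SL(V)$ is \emph{dominated along $\Lc$} if there are $\delta,C>0$ and $\theta<1$ such that
\begin{enumerate}
\item[(D1)] $\|\rho(uu')\|\ge\delta\|\rho(u)\|\,\|\rho(u')\|$ whenever the concatenation $uu'$ is in $\Lc$;
\item[(D2)] $\gap(\rho(u))\le C\theta^{|u|}$ for all $u\in\Lc$.
\end{enumerate}
\end{definition}

The next two lemmas are forms of the avalanche principle of \cite{GS}.

\begin{lemma}\label{lem:open}
If $\rho$ is dominated along $\Lc$, then there are $c>0$ and a neighbourhood of $\rho$ in which every $\rho'$ satisfies $\spr(\rho'(u))\ge e^{c|u|}$ for all cyclically reduced primitive $u$.
\end{lemma}

\begin{proof}
Decrease $\delta$ so that $\delta\le1$ and (D1) is strict. For $M\in\SL(V)$ we have $\|\wedge^2M\|\ge1$, so $\|M\|^2\geq1/\gap(M)$. Hence for some $n$, all words $b\in\Lc$ of length $n$ satisfy $\gap(\rho(b))<\delta^2/32$ and $\|\rho(b)\|>8/\delta$. These inequalities, and (D1) for pairs of words of length $n$, are finite in number. So they hold for all $\rho'$ near $\rho$.

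Cut $u^{nm}$ into $m|u|$ blocks $b_i$ of length $n$, and write $\rho'(b_i)=c_i(v_i\otimes f_i+R_i)$ as in \eqref{eq:cartan}. By (D1), $|f_i(v_{i+1})|\ge15\delta/16$. Suppose that $|f_{i+1}(x)|\ge\frac\delta2\|x\|$. Then
$$y=\rho'(b_{i+1})x=c_{i+1}f_{i+1}(x)(v_{i+1}+e),\qquad\|e\|\le\delta/16.$$
It follows that $|f_i(y)|\ge\frac\delta2\|y\|$ and $\|y\|\ge2\|x\|$. By induction $\|\rho'(u^{nm})\|\ge2^{m|u|}$, and so $\spr(\rho'(u))\ge2^{|u|/n}$.
\end{proof}

\begin{lemma}\label{lem:product}
Let $K$ be non-Archimedean and $\eta<\delta^2\le1$. Let $M_i=c_i(v_i\otimes f_i+R_i)$ for $1\le i\le n$, where $v_i,f_i$ are unit vectors and $\|R_i\|\le\eta$. Let $L_i\in\GL(V)$ satisfy $|f_i(L_iv_{i+1})|\ge\delta\|L_i\|$. Then
$$M_1L_1M_2\cdots L_{n-1}M_n=\prod_{i=1}^nc_i\prod_{i=1}^{n-1}f_i(L_iv_{i+1})\cdot(v_1\otimes f_n+R),\qquad\|R\|\le\eta/\delta^2 .$$
\end{lemma}

\begin{proof}
Expand the product. A term involving $j\ge1$ of the $R_i$ retains all but at most $2j$ of the scalars $f_i(L_iv_{i+1})$. Relative to the main term its norm is therefore at most $(\eta/\delta^2)^j$. Now apply the ultrametric inequality.
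\end{proof}

\subsection{A generic subgroup is discrete or has open closure}
The following proposition holds in every characteristic. Its proof follows the lines of Barnea--Larsen \cite{BL} and Shalom \cite[Proposition 8.4]{Sha}, as used in \cite{Gla}. We replace the trace of the adjoint representation by a ratio of traces.

\begin{proposition}\label{prop:generic}
Let $\G$ be as in Theorem~\ref{thm:main} and let $k\ge2$. Almost every $\rho:F_k\to\G(K)$ is injective and has an image whose closure is discrete or open. In particular, for almost every $\rho$, if the image is non-discrete and unbounded then it is dense.
\end{proposition}

We use Pink's theorem in the following form. It is stated in \cite{Pink} for the adjoint groups, and we have passed to their simply connected covers.

\begin{theorem}[{\cite[Theorem 0.2 and \S1]{Pink}}]\label{thm:pink}
Let $K$ be non-Archimedean, let $M<\G(K)$ be compact and Zariski dense, and let $M'$ be the closure of its commutator subgroup. There are a closed subfield $E$ of finite index in $K$, a simply connected absolutely almost simple $E$-group $\G_0$, and a $K$-isogeny $\varphi:\G_0\times_EK\to\G$, such that $M'$ is the image of an open subgroup of $\G_0(E)$. The isogeny $\varphi$ is an isomorphism or is non-standard.
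\end{theorem}

Non-standard isogenies exist only when the Dynkin diagram has an edge of multiplicity $p=\operatorname{char}K$. Such an isogeny sends the coroots of short simple roots to $p$ times the coroots of long simple roots, and the coroots of long simple roots to the coroots of short simple roots.

\begin{proof}[Proof of Proposition~\ref{prop:generic}]
If $K=\C$, regard $\G$ as a real group by restriction of scalars. Proper subvarieties are nullsets and $\G(\overline K)$ contains free groups, so almost every $\rho$ is injective. Put $a=\rho(x_1)$ and $b=\rho(x_2)$. Outside countably many proper subvarieties, $a$ generates a Zariski dense subgroup of a maximal torus. Only finitely many closed subgroups contain this torus, so $\langle a,b\rangle$ is almost surely Zariski dense.

Assume this, and suppose that $L=\overline{\rho(F_k)}$ is not discrete. In the Archimedean case its Lie algebra is a non-zero ideal, so $L$ is the whole of the connected group $\G(K)$. Now let $K$ be non-Archimedean. An unbounded open subgroup of $\G(K)$ is the whole group \cite{Pra}, so it remains to show that $L$ is almost surely open.

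Let $\sigma:\G\to\GL(V_0)$ be the irreducible representation over $\overline K$ whose highest weight is the sum of the fundamental weights of the long simple roots. (If there is one root length, all roots count as long.) This weight is invariant under diagram automorphisms, so the character $\chi$ of $\sigma$ is defined over $K$. Put
$$\psi(a)=\chi(a)\chi(a^{-1}),\qquad\Theta(a,b)=\frac{\chi(ab)}{\chi(a)\chi(b)} .$$
These are defined almost everywhere.

\emph{If $L$ is not open, then $\psi(a)$ and $\Theta(a,b)$ lie in a proper closed subfield.}
Let $M$ be the intersection of $L$ with a compact open subgroup. It is infinite and commensurated by $L$. So the identity component of its Zariski closure is non-trivial and normal in $\G$, and $M$ is Zariski dense. Apply Theorem~\ref{thm:pink}.

If $\varphi$ is an isomorphism, then $E\neq K$ because $M'$ is not open, and $\chi(M')\subset E$. If $\varphi$ is non-standard, the highest weight of $\sigma\circ\varphi$ is divisible by $p$. Then $\sigma\circ\varphi$ is a Frobenius twist, and $\chi\circ\varphi$ is the $p$-th power of a character defined over $E$. In both cases $\chi(M')$ lies in a proper closed subfield $E'$ of $K$.

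Let $\mathcal A$ be the $E'$-span of $\sigma(M')$. By Burnside's theorem and the non-degeneracy of the trace form, $\mathcal A$ is an $E'$-form of the algebra $\End(V_0)$. The same holds for every open subgroup of $M$ in place of $M$, so by dimension all these subgroups give the same algebra. As $L$ commensurates $M$, the group $\sigma(L)$ normalizes $\mathcal A$. By the Skolem--Noether theorem $\sigma(L)\subset\overline K^\times\mathcal A^\times$. The scalars cancel in $\psi$ and $\Theta$, so $\psi(a),\Theta(a,b)\in E'$.

\emph{This happens only on a nullset.}
The function $\psi$ is not constant, because $V_0\otimes V_0^*$ has a non-zero weight of multiplicity one. So for almost every $a$, the closed subfield $K_a$ generated by $\psi(a)$ is infinite, and hence has finite index. The extension $K/K_a$ is generated by a root of unity and a uniformizer, so it is simple and has finitely many intermediate fields. The proper ones are nullsets in $K$. By Fubini's theorem it suffices to show that the differential of $\Theta$ in the variable $b$ does not vanish identically. For then $\Theta(a,\cdot)$ is almost everywhere a submersion, for almost every $a$.

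Let $X$ be a root vector of a long simple root, so that $Y=d\sigma(X)$ is nilpotent and non-zero. If the differential vanished, we would have
$$\tr(\sigma(ab)Y)/\chi(ab)=\tr(\sigma(b)Y)/\chi(b)$$
identically. So $\tr(\sigma(\cdot)Y)$ would be a constant multiple of $\chi$. By Burnside's theorem $Y$ would be scalar, which it is not.
\end{proof}

\begin{remark}\label{rem:pairs}
If $\G(K)$ is not compact, then the pairs generating a dense subgroup have positive measure, and in particular $d(A)=2$. For non-Archimedean $K$, take $a$ in a compact open subgroup and $b$ with $\spr(\Ad b)>1$. For Archimedean $K$, take both in a \emph{Zassenhaus neighbourhood} of $1$, in which any elements that generate a discrete group generate a nilpotent one.
\end{remark}

\section{Primitive stable representations in higher rank}\label{sec:higher}

In this section $K$ is non-Archimedean, $\rk_K\G\ge2$ and $k\ge3$. We prove the following.

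\begin{proposition}\label{prop:construct}
There are an exterior power $\pi$ of $\Ad$, a homomorphism $\rho:F_k\to\G(K)$ and an element $1\neq w\in F_k$ such that $\pi\rho$ is dominated along $\Lc$ and $\rho(w)$ lies in a compact subgroup.
\end{proposition}

The factor $\Phi$ will map to a Schottky group with a very thin limit set, and $z$ to a very long translation. The flags of $z$ will be in general position with respect to $\rho(\Phi)$, except that cancellation is allowed in the words $z^{\eps}g^nz^{-\eps}$. Primitive words never see this cancellation, by Lemma~\ref{lem:block}. In rank two it is enough to make $zg^{\pm1}z^{-1}g$ elliptic.

\subsection{A split subgroup of rank two}
There is a central isogeny from $\SL_3$ or $\Sp_4$ onto a $K$-subgroup of $\G$ \cite[Proposition I.1.6.2]{Mar}. Let $H$ be $\SL_3(K)$ or $\Sp_4(K)$ accordingly. We construct $\rho$ with values in $H$, and then compose with $H\to\G(K)$.

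Let $T<H$ be a maximal split torus, and let $B=TU$ and $B^-=TU^-$ be opposite Borel subgroups. Let $\alpha,\beta$ be the simple roots. Let $n_\alpha,n_\beta,n_0\in H$ represent the reflections $s_\alpha,s_\beta$ and the longest element $w_0$. Two flags $hB$ and $h'B$ are \emph{opposite} if $h^{-1}h'\in Bn_0B$. For a cocharacter $\nu$ we write $t^\nu$ for $\nu(t)$. Let $\mu$ be the sum of the positive coroots, and put
\begin{equation}\label{eq:lambda}
\lambda=s_\alpha\mu+s_\beta\mu=2\mu-2\alpha^\vee-2\beta^\vee .
\end{equation}
Then $\alpha(\lambda)=-2\alpha(\beta^\vee)>0$, likewise $\beta(\lambda)>0$, and $w_0\lambda=-\lambda$.

Let $\gf_+$ be the sum of the positive weight spaces of $\lambda$ in the Lie algebra $\gf$ of $\G$. Let $\pi$ be the representation on $V=\wedge^{\dim\gf_+}\gf$. We omit $\pi$ from the notation. The weights of $\lambda$ on $V$ lie in an interval $[-N,N]$, and $\pm N$ have multiplicity one. Let $P_\pm$ be the projections onto these two lines along the other weight spaces. Choose $v_0\ne0$ in the image of $P_+$ and a functional $f_0\neq0$ with $f_0P_-=f_0$. For $h\in H$ put
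$$v(h)=hv_0,\qquad f(h)=f_0\circ h^{-1},$$
and let $\hat v(h),\hat f(h)$ be their normalizations.

The group $B$ preserves $Kv_0$ and $Kf_0$. No non-trivial element of the Weyl group preserves $Kv_0$, since the roots of $H$ occur as weights in $\gf$. By the Bruhat decomposition, the orbit of the line $Kv_0$ is $H/B$, and
\begin{equation}\label{eq:opp}
f(h)(v(h'))\neq0\iff hB\text{ and }h'B\text{ are opposite.}
\end{equation}

Let $y=h_+t^\lambda n_0h_-^{-1}$ with $h_\pm\in H$. Then $y^{-1}=h_-t^\lambda n_0^{-1}h_+^{-1}$. Now $t^{-N}t^\lambda=P_++O(1/|t|)$, and $P_+n_0^{\pm1}$ is a multiple of $v_0\otimes f_0$. So for fixed $h_\pm$ and large $|t|$,
\begin{equation}\label{eq:long}
y^{\eps}=c_\eps\bigl(\hat v(h_\eps)\otimes\hat f(h_{-\eps})+R_\eps\bigr),\qquad\|R_\eps\|=O(1/|t|),\quad\eps=\pm1.
\end{equation}

\subsection{A thin Schottky group}
Choose pairwise opposite flags $h_xB$, one for each letter $x$ of $\Phi$. For $r\in K$ of large absolute value put
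$$\rho(x_i)=h_{x_i}\,r^\lambda n_0\,h_{x_i^{-1}}^{-1},\qquad i<k .$$
By \eqref{eq:opp}, \eqref{eq:long} and Lemma~\ref{lem:product}, every reduced word $\gamma=y_1\cdots y_n\in\Phi$ satisfies
\begin{equation}\label{eq:schottky0}
\rho(\gamma)=c\bigl(\hat v(h_{y_1})\otimes\hat f(h_{y_n^{-1}})+R\bigr),\qquad\|R\|=O(1/|r|),
\end{equation}
uniformly in $\gamma$, where
$$|c|=\prod_{i\le n}\|\rho(y_i)\|\prod_{i<n}\bigl|\hat f(h_{y_i^{-1}})(\hat v(h_{y_{i+1}}))\bigr|.$$
The factors in the last product are at least some $\delta_0>0$ that does not depend on $r$. Since $\|\wedge^2\cdot\|$ is submultiplicative, we get, for reduced concatenations $\gamma\gamma'$,
\begin{equation}\label{eq:schottky}
\|\rho(\gamma\gamma')\|\ge\delta_0\|\rho(\gamma)\|\,\|\rho(\gamma')\|,\qquad\gap(\rho(\gamma))\le\theta^{|\gamma|},
\end{equation}
with $\theta=O(1/|r|)$.

In particular $\rho(g)$ has a simple eigenvalue of largest absolute value. By \eqref{eq:schottky0}, its eigenline is the limit of the lines $K\rho(g^n)v(h_{x_1})$, and is within $O(1/|r|)$ of $Kv(h_{x_1})$. So it is a point of the compact orbit $H/B$, close to $h_{x_1}B$. Likewise the dominant eigenline of $\rho(g^{-1})$ is a point of $H/B$ close to $h_{x_1^{-1}}B$. Fix $r$ so large that these two flags are opposite and
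\begin{equation}\label{eq:thin}
\theta<(2k)^{-2N}.
\end{equation}

After conjugating $\rho|_\Phi$ and transporting the norm, we may assume that the two flags are $B$ and $n_0B$. This preserves \eqref{eq:schottky}. Now $a=\rho(g)$ lies in $T$, and $a^{\pm n}$ converges projectively to $P_\pm$. The element $a$ is regular. Indeed, for a root $\psi$ the eigenvalues of $a$ on $v_0$ and on its reflection under $s_\psi$ are different, and their ratio is a power of $\psi(a)$.

\subsection{A flag in Coxeter position}
The next lemma is a variant of Steinberg's normal form for regular elements \cite{Ste}.

\begin{lemma}\label{lem:coxeter}
There is $h\in H$ such that $h^{-1}ah\in n_\alpha Bn_\beta$ and $hB$ is opposite to both $B$ and $n_0B$.
\end{lemma}

\begin{proof}
As $a$ is regular, the map $u\mapsto a^{-1}u^{-1}au$ is a bijection of $U^-$, by induction on the height of roots. So $a$ is conjugate to $au_1u_2$, where $u_1,u_2$ are non-trivial elements of the root groups $U_{-\alpha},U_{-\beta}$. This element lies in $Bn_\alpha Bn_\beta B$. A further conjugate lies in $Bn_\alpha Bn_\beta=U_\alpha n_\alpha Bn_\beta$, and yet another in $n_\alpha Bn_\beta U_\alpha$. The last set equals $n_\alpha Bn_\beta$, because $s_\beta\alpha>0$. This gives $h$.

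Let $c\in\{1,n_0\}$, and define the Weyl group element $\omega(y)$ by $c^{-1}y\in B\omega(y)B$. Then $\omega(ay)=\omega(y)$. Since $ahn_\beta B=hn_\alpha B$, we have $\omega(hn_\beta)=\omega(hn_\alpha)$. Put $\omega=\omega(h)$. This common value lies in $\{\omega,\omega s_\alpha\}\cap\{\omega,\omega s_\beta\}$, so it equals $\omega$. This is possible only if $\omega s_\alpha$ and $\omega s_\beta$ are both shorter than $\omega$. Hence $\omega=w_0$.
\end{proof}

\subsection{All other positions are generic}
For $s_+,s_-\in\Oc^\times$ put
$$h_\pm=s_\pm^\lambda h,\qquad v_\pm=\hat v(h_\pm),\qquad f_\pm=\hat f(h_\pm).$$
Note that $h_\pm^{-1}ah_\pm=h^{-1}ah$. Call a triple $(\eps,\gamma,\eps')$, with $\gamma\in\Phi$, \emph{exceptional} if $\eps=\eps'$ and $\gamma\in\langle g\rangle$.

\begin{lemma}\label{lem:general}
For almost every $(s_+,s_-)$ there is $\delta>0$ such that
$$|f_\eps(\rho(\gamma)v_{\eps'})|\ge\delta\|\rho(\gamma)\|$$
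for all non-exceptional triples $(\eps,\gamma,\eps')$.
\end{lemma}

\begin{proof}
Put $v=v(h)$ and $f=f(h)$. By Lemma~\ref{lem:coxeter} and \eqref{eq:opp}, $P_\pm v\neq0$ and $fP_\pm\neq0$. Let $\mathcal C$ be the set of limit points of the normalized operators $\rho(\gamma)$ as $|\gamma|\to\infty$. By \eqref{eq:schottky} it consists of operators $v'\otimes f'$ of rank one. By compactness it suffices to show that, for almost every $(s_+,s_-)$,
\begin{equation}\label{eq:nonzero}
f(s_\eps^{-\lambda}Ms_{\eps'}^{\lambda}v)\neq0
\end{equation}
for $M=\rho(\gamma)$ with $(\eps,\gamma,\eps')$ non-exceptional, and for all $M\in\mathcal C$ and all signs.

\emph{The operators $\rho(\gamma)$.} There are countably many, so we need only show that each Laurent polynomial \eqref{eq:nonzero} is non-zero. If $\eps\ne\eps'$ and $\gamma=g^n$, the coefficient of $s_\eps^{-N}s_{\eps'}^N$ is $f(P_+a^nP_+v)\neq0$.

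If $\gamma\notin\langle g\rangle$, the ends $g^\infty$ and $\gamma g^\infty$ of the Cayley tree are different. So there are $m$ and $\gamma'$ such that $g^{-n}\gamma g^n$ has reduced form $g^{m-n}\gamma'g^{n-m}$ for all $n\ge m$. By \eqref{eq:schottky}, $\|a^{-n}\rho(\gamma)a^n\|$ is at least a constant times $\|a^{-n}\|\,\|a^n\|$. In the limit $P_-\rho(\gamma)P_+\neq0$. Hence the coefficient of $s_\eps^Ns_{\eps'}^N$, which is $f(P_-\rho(\gamma)P_+v)$, is non-zero.

\emph{The limit operators.} For $M=v'\otimes f'$ the left side of \eqref{eq:nonzero} is the product of $f(s_\eps^{-\lambda}v')$ and $f'(s_{\eps'}^\lambda v)$. We treat the first factor. The second is handled in the same way, with suffixes in place of prefixes. Let $\Lambda$ be the set of unit vectors $v'$ that occur, and put
$$Q_{v'}(s)=s^Nf(s^{-\lambda}v').$$
This is a polynomial of degree at most $2N$, whose extreme coefficients are $f(P_\pm v')$.

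For each reduced $\gamma$, either all the words $g^n\gamma$ or all the words $g^{-n}\gamma$, $n>0$, are reduced. Passing to the limit in \eqref{eq:schottky} gives $\|P_\eps v'\|\ge\delta_0\|P_\eps\|$ for some sign $\eps$. So each $Q_{v'}$ has a coefficient of absolute value at least $c$, for a fixed $c>0$. Factor $Q_{v'}$ over $\overline K$ and apply Gauss's lemma. For $\eta<c$, this shows that the set $\{s\in\Oc\mid|Q_{v'}(s)|\le\eta\}$ is covered by $2N$ discs of radius $(\eta/c)^{1/2N}$.

Let $\gamma_1$ be a reduced word of length $n$. By \eqref{eq:cartan} and \eqref{eq:schottky}, for every $\gamma$ beginning with $\gamma_1$ the normalized $\rho(\gamma)$ is within $\theta^n/\delta_0$ of an operator with image in a line that depends only on $\gamma_1$. So, up to unit scalars, $\Lambda$ is covered by $(2k)^n$ balls of radius $\theta^n/\delta_0$ centred in $\Lambda$. If $Q_{v'}(s)=0$ for some $v'\in\Lambda$, then $|Q_{v''}(s)|=O(\theta^n)$ for one of the centres $v''$. The set of such $s\in\Oc^\times$ therefore has measure
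$$O\bigl((2k)^n\theta^{n/2N}\bigr).$$
By \eqref{eq:thin} this tends to $0$ as $n\to\infty$.
\end{proof}

\subsection{The last generator}
Fix $s_\pm$ and $\delta\le1$ as in Lemma~\ref{lem:general}, and put
$$\rho(z)=h_+t^\lambda n_0h_-^{-1}.$$

\begin{lemma}\label{lem:dominated}
If $|t|$ is large, then $\rho$ is dominated along $\Lc$.
\end{lemma}

\begin{proof}
By \eqref{eq:long} we may assume that $\rho(z^\eps)=c_\eps(v_\eps\otimes f_{-\eps}+R_\eps)$ with $\|R_\eps\|<\delta^4\theta$. Let
$$u=\gamma_0z^{\eps_1}\gamma_1\cdots z^{\eps_n}\gamma_n\in\Lc,\qquad\gamma_i\in\Phi .$$
By Lemma~\ref{lem:block}, and because $u$ is reduced, none of the triples $(-\eps_i,\gamma_i,\eps_{i+1})$ is exceptional. So for $n\ge1$, Lemma~\ref{lem:product} expresses $\rho(u)$ as an explicit multiple of
$$\rho(\gamma_0)(v_{\eps_1}\otimes f_{-\eps_n}+R)\rho(\gamma_n),\qquad\|R\|<\delta^2 .$$
Lemma~\ref{lem:general}, applied with unequal signs, shows that $\|\rho(\gamma)v_\pm\|$ and $\|f_\pm\rho(\gamma)\|$ are at least $\delta\|\rho(\gamma)\|$ for all $\gamma\in\Phi$. Hence $R$ does not affect the norm, and
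$$\|\rho(u)\|=\prod_{i=1}^n\|\rho(z^{\eps_i})\|\prod_{i=0}^nm_i .$$
Here $m_0=\|\rho(\gamma_0)v_{\eps_1}\|$, $m_n=\|f_{-\eps_n}\rho(\gamma_n)\|$, and $m_i=|f_{-\eps_i}(\rho(\gamma_i)v_{\eps_{i+1}})|$ for $0<i<n$. For $n=0$ the formula holds with $m_0=\|\rho(\gamma_0)\|$. In all cases
$$\delta\|\rho(\gamma_i)\|\le m_i\le\|\rho(\gamma_i)\|.$$

Cutting $u$ in two splits a single $\gamma_i$ and leaves all the other factors unchanged. So \eqref{eq:schottky} gives (D1), with constant $\delta\delta_0$. Submultiplicativity of $\|\wedge^2\cdot\|$ gives
$$\gap(\rho(u))\le\delta^{-2(n+1)}(\delta^4\theta)^n\prod_i\theta^{|\gamma_i|}\le\delta^{-2}\theta^{|u|},$$
which is (D2).
\end{proof}

\subsection{An elliptic element}
Let $e=-1$ if $H=\SL_3(K)$ and $e=1$ if $H=\Sp_4(K)$. Put $w=zg^ez^{-1}g$.

\begin{lemma}\label{lem:elliptic}
If $|t|$ is large, then $\rho(w)$ lies in a compact subgroup of $H$.
\end{lemma}

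\begin{proof}
Put $a_0=h^{-1}ah\in n_\alpha Bn_\beta$. Then
$$h_+^{-1}\rho(w)h_+=t^\lambda\,(n_0a_0^en_0^{-1})\,t^{-\lambda}\,a_0 .$$
In $\SL_3$ conjugation by $w_0$ exchanges $s_\alpha$ and $s_\beta$, and in $\Sp_4$ it fixes them. So in both cases $n_0a_0^en_0^{-1}\in n_\alpha B^-n_\beta$. Thus $\rho(w)$ is conjugate to
$$w_t=t^\lambda\,n_1u^-n_2\,t^{-\lambda}\,n_3un_4 .$$
Here $u\in U$ and $u^-\in U^-$, the elements $n_1,n_3$ represent $s_\alpha$, the elements $n_2,n_4$ represent $s_\beta$, and none of these depends on $t$.

Put $q=s_\beta\mu$. In the product $w_tt^q$, move the cocharacter from right to left, using \eqref{eq:lambda}. It becomes successively
$$\mu,\quad s_\alpha\mu,\quad-s_\beta\mu,\quad-\mu,\quad-s_\alpha\mu,\quad q .$$
Therefore
$$t^{-q}w_tt^q=n_1\,(t^\mu u^-t^{-\mu})\,n_2n_3\,(t^{-\mu}ut^\mu)\,n_4 .$$
As $\mu$ is strictly dominant, this tends to $n=n_1n_2n_3n_4$ when $|t|\to\infty$.

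The element $n$ represents $\varrho=(s_\alpha s_\beta)^2$, which is a rotation of order $m=3$ or $m=2$. So $n^m\in T$ is fixed by $\varrho$. Since $1+\varrho+\dots+\varrho^{m-1}=0$ on the character lattice, $n^{m^2}=1$. Hence $n$ lies in a compact open subgroup, and so does $t^{-q}w_tt^q$ for large $|t|$.
\end{proof}

Lemmas~\ref{lem:dominated} and~\ref{lem:elliptic} prove Proposition~\ref{prop:construct}.

\section{Free groups of odd rank in $\PSL_2(\R)$}

Let $k\ge3$ be odd. Let $\Nc\subset\Hom(F_k,\PSL_2(\R))$ be the set of representations that are discrete and faithful on every free factor of rank $k-1$. A limit of discrete faithful representations of a non-abelian free group is discrete and faithful \cite{Jor}, so $\Nc$ is closed. It is invariant under $\Aut(F_k)$ and under conjugation. If $\rho\in\Nc$, then no non-trivial element of a proper free factor fixes a point of the hyperbolic plane $\HH^2$.

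\subsection{Shortest carrier graphs}
A \emph{carrier graph} for $\rho$ is a finite graph $X$ with an identification $\pi_1X=F_k$, together with a $\rho$-equivariant map $j:\widetilde X\to\HH^2$ that is geodesic on edges. Its length is the sum of the lengths of the edges of $X$. Let $m(\rho)$ be the infimum of these lengths. It is constant on orbits of $\Aut(F_k)\times\PSL_2(\R)$.

\begin{lemma}\label{lem:shortest}
The closure of the orbit of any $\rho\in\Nc$ contains a representation $\rho_\infty$ that has a carrier graph of length $m(\rho_\infty)$. This graph can be taken trivalent, with edges of positive length meeting at angles $2\pi/3$.
\end{lemma}

\begin{proof}
Take carrier graphs whose lengths tend to $m(\rho)$. Vertices of valence one or two can be removed without increasing the length, which leaves finitely many possible graphs. So there are $\rho_n$ in the orbit of $\rho$ with carrier graphs $j_n$ on a single marked graph $X$, whose lengths tend to $m(\rho)$, and which send a given vertex of $\widetilde X$ to a given point. A subsequence converges to a pair $(\rho_\infty,j)$ of length $m(\rho)$. A shorter carrier graph for $\rho_\infty$ would deform to one for $\rho_n$ of length less than $m(\rho_n)$. So $j$ is shortest.

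An embedded cycle of $X$ is primitive and $\rho_\infty\in\Nc$. Hence the edges of length zero form a forest, which we collapse. If two edges met at an angle less than $2\pi/3$, replacing short initial segments of them by a tripod would decrease the length. As all valences are at least three, the lemma follows.
\end{proof}

\subsection{Faces}
Fix $\rho_\infty$, $X$ and $j$ as in the lemma. A \emph{face} is an oriented line in $\widetilde X$ whose image turns left at every vertex. As $\rho_\infty$ preserves orientation, $F_k$ permutes the faces. Each face covers a closed path in $X$, its \emph{face cycle}, and each oriented edge of $X$ occurs exactly once in exactly one face cycle.

The face cycles are the boundary components of an oriented surface that retracts to $X$. If this surface has genus $p$, their number is $k+1-2p$. \emph{Since $k$ is odd, there are at least two face cycles.} Hence no face cycle crosses every edge twice. If a face cycle crosses an edge twice, it crosses all the adjacent edges. As $X$ is connected, each face cycle therefore crosses some edge exactly once, and so represents a primitive element.

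\begin{lemma}\label{lem:arc}
The map $j$ is injective on every arc of a face that is at most one period long.
\end{lemma}

\begin{proof}
Suppose that $[P,Q]$ is such an arc, with $P\neq Q$ and $j(P)=j(Q)$. Subdivide $X$ so that $P$ and $Q$ are vertices, and let $\xi$ be the projection of the arc to $X$. It crosses each edge at most twice.

Suppose that $\xi$ crosses some edge $e$ exactly once. Attach to $X$ a new edge $e'$ joining the ends of $\xi$, and a disc along $e'\xi^{-1}$. The resulting complex collapses both to $X$ and to $X'=(X\setminus e)\cup e'$. So $X'$ is a carrier graph in which $e'$ has length zero. It is shorter than $X$, which is impossible.

So $\xi$ crosses each edge twice or not at all. It is then a cycle modulo $2$, and hence is closed. Thus $Q=\gamma P$ for some $\gamma\neq1$, and $\rho_\infty(\gamma)$ fixes $j(P)$. But $\xi$ does not cross every edge twice, so it misses an edge. Hence $\gamma$ lies in a proper free factor. This contradicts $\rho_\infty\in\Nc$.
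\end{proof}

\subsection{Periodic convex curves}
The proof of the next lemma adapts Hopf's secant proof of the Umlaufsatz.

\begin{lemma}\label{lem:convex}
Let $b\in\PSL_2(\R)$ be hyperbolic or parabolic. Let $c:\R\to\HH^2$ be a polygonal curve with $c(\tau+1)=b\,c(\tau)$, which has at least one vertex and turns left by less than $\pi$ at each vertex. If $c$ is injective on every interval $[\tau,\tau+1]$, then $c$ is a proper embedding.
\end{lemma}

\begin{proof}
For $\tau<\tau'\le\tau+1$, let $\zeta(\tau,\tau')\in\partial\HH^2$ be the endpoint of the ray from $c(\tau)$ through $c(\tau')$. Lift $\zeta$ to a continuous map $\tilde\zeta$ into the universal cover $\R$ of $\partial\HH^2$. Then $\tilde\zeta(\tau+1,\tau'+1)=\tilde b\,\tilde\zeta(\tau,\tau')$ for a certain lift $\tilde b$ of $b$.

Use the upper half-plane model in which $\infty$ is the repelling or parabolic fixed point of $b$. Then $b$ does not increase imaginary parts, so $\zeta(\tau,\tau+1)$ is never $\infty$. Hence $\tilde\zeta(\tau,\tau+1)$ is bounded. So $\tilde b$ has a fixed point, and it fixes every lift of every fixed point of $b$.

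For small $\eta>0$, the function $\tau\mapsto\tilde\zeta(\tau,\tau+\eta)$ is monotone and non-constant. Indeed, it is constant while both points lie on one edge. While they straddle a vertex, each secant crosses the earlier ones from right to left. If this function took a value fixed by $\tilde b$ at some $\tau$, it would take the same value at all integer translates of $\tau$, and so would be constant. Therefore no forward tangent ray of $c$ ends at a fixed point of $b$. Here the tangent rays at a vertex are all the rays between the incoming and the outgoing direction.

The same argument for the reversed curve gives the same conclusion for backward tangent rays. So no tangent direction is vertical, and the real part of $c$ is strictly monotone. Thus $c$ is injective. It is proper because $\langle b\rangle$ acts properly on $\HH^2$.
\end{proof}

\subsection{Filling in the faces}
\begin{proof}[Proof of Theorem~\ref{thm:odd}]
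Let $\rho\in\Nc$, and take $\rho_\infty,X,j$ as above. For $\rho'$ near $\rho_\infty$, define a carrier graph $j'$ on $X$ by keeping the image of one vertex from each $F_k$-orbit. The cyclic orders at the vertices are unchanged and the angles stay near $2\pi/3$. By compactness the conclusion of Lemma~\ref{lem:arc} persists. Choose such a $\rho'$ in the orbit of $\rho$, so that $\rho'\in\Nc$. The face cycles are primitive, so their images under $\rho'$ are hyperbolic or parabolic. By Lemma~\ref{lem:convex}, $j'$ embeds every face properly in $\HH^2$.

Along each face, attach to $\widetilde X$ the closed region of $\HH^2$ that lies to the left of its image. Every edge receives one region on each side, and the three angles at every vertex add up to $2\pi$. We obtain a connected hyperbolic surface $Y$ with an action of $F_k$, and $j'$ extends to an equivariant local isometry $Y\to\HH^2$.

There is $\eta>0$ such that this map sends every $\eta$-ball of $Y$ isometrically onto a ball. Near $\widetilde X$ this holds by cocompactness, and away from $\widetilde X$ the balls lie inside the attached regions. So the map is a covering, and hence an isometry. Therefore $\widetilde X$ is properly embedded in $\HH^2$. Since $F_k$ acts freely and properly on $\widetilde X$, the representation $\rho'$ is discrete and faithful. Hence so is $\rho$.
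\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:odd}]
A faithful representation in $\SL_2(\R)$ stays faithful in $\PSL_2(\R)$, since $F_k$ has trivial centre. If $\rho$ is faithful and not discrete, then by Theorem~\ref{thm:odd} some free factor of rank $k-1$ has non-discrete image. Its closure has positive dimension and contains a non-abelian free group, so it is the whole group. Finally, almost every $\rho$ is faithful and has no parabolic elements in its image. If such a $\rho$ is discrete, it is Schottky.
\end{proof}

\section{Proof of the main theorem}

If $\G(K)$ is not compact, it has no proper closed subgroup of finite index. So a tuple in $\G(K)$ generates a dense subgroup if and only if its image in $A$ does. Ergodicity for $\G(K)$ therefore implies ergodicity for $A$. The invariant function with which we disprove ergodicity factors through the adjoint representation. So in the non-compact cases we may assume that $A=\G(K)$.

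\subsection{The ergodic cases}
Let $f$ be a bounded measurable invariant function on $D_{k,A}$, extended by zero to $A^k$.

\emph{Case (1).} For $K=\R$ this is \cite[Theorem 1.6]{Gel08}. If $K$ is non-Archimedean, $\G(K)$ is the norm one group of a division algebra \cite{BT}, and so $A$ is prosolvable. By Proposition~\ref{prop:generic} an open pro-$p$ subgroup of $A$ is finitely generated, so its Frattini subgroup is open. Hence $D_{k,A}$ is open and has positive measure.

Dunwoody's theorem \cite{Dun} says that $\Aut(F_k)$ is transitive on the generating $k$-tuples of a finite solvable group $Q$ when $k>d(Q)$. So for each open normal subgroup $A'$, the conditional expectation of $f$ on $(A/A')^k$ is constant on the generating tuples. Let $A'$ decrease to the trivial group. By the martingale theorem, $f$ is almost everywhere constant on $D_{k,A}$.

\emph{Case (2).} Given Proposition~\ref{prop:generic}, we can follow Glasner's scheme \cite{Gla}. The group $A$ acts properly and without inversions on its Bruhat--Tits tree. The sets $\Ell$ and $\Hyp$ of elliptic and hyperbolic elements are open and non-empty. Almost every pair in $\Ell\times\Hyp$ generates a free group, which is then non-discrete and unbounded. By Proposition~\ref{prop:generic}, almost every such pair generates a dense subgroup. Put
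$$O_{ij}=\{(a_1,\dots,a_k)\in A^k\mid a_i\in\Ell,\ a_j\in\Hyp\}.$$

Every orbit in $D_{k,A}$ meets $O_{12}$. Indeed, by Weidmann's theorem \cite[Theorem 7]{Wei}, an action of $F_k$ on a tree without inversions either is free or has an elliptic primitive element. A dense subgroup of $A$ does not act freely, so we may assume that some $a_i$ is elliptic. If all the $a_i$ are elliptic, then, having no common fixed vertex, two of them have a hyperbolic product \cite[I.6.5]{Ser}. In either case Nielsen transformations lead into $O_{12}$.

Nielsen transformations multiply each of the other coordinates by any element of $\langle a_i,a_j\rangle$, and a dense subgroup of $A^{k-2}$ acts ergodically on $A^{k-2}$ by translations. So $f=f_{ij}(a_i,a_j)$ almost everywhere on $O_{ij}$, for some function $f_{ij}$ on $\Ell\times\Hyp$.

On $\Ell\times\Hyp\times\Hyp\times A^{k-3}$ we get $f_{12}(a_1,a_2)=f_{13}(a_1,a_3)$ almost everywhere. By Fubini's theorem $f_{12}$ does not depend on $a_2$. On $\Ell\times\Hyp\times\Ell\times A^{k-3}$ we get $f_{12}(a_1,a_2)=f_{32}(a_3,a_2)$, so $f_{12}$ does not depend on $a_1$ either. Thus $f$ is almost everywhere constant on $O_{12}$, and hence on $D_{k,A}$.

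\emph{Case (3).} By Corollary~\ref{cor:odd}, almost every dense representation is redundant. The action on the redundant representations in $\SL_2(\R)$ is ergodic by \cite[Theorem 2.1]{GM}.

\subsection{The non-ergodic cases}
In each remaining case we find $\pi$, $c$ and $\Uc$ as in Theorem~\ref{thm:higher}. This is enough. The function
$$\kappa(\rho)=\inf\{\log\spr(\pi\rho(u))\mid u\text{ primitive}\}$$
is measurable and $\Aut(F_k)$-invariant, and $\kappa\ge c$ on $\Uc\cap D_{k,A}$, a set of positive measure. On the other hand $\kappa(\rho)<c$ when $\rho(x_1),\rho(x_2)$ generate a dense subgroup and $\rho(x_3)$ is close to $1$. By Remark~\ref{rem:pairs} this is also a set of positive measure.

\emph{Non-Archimedean groups of higher rank.} Take $\pi,\rho,w$ from Proposition~\ref{prop:construct}, and a compact open subgroup $A_0$ containing $\rho(w)$. Let $\Uc$ be the set of $\rho'$ in the neighbourhood given by Lemma~\ref{lem:open} with $\rho'(w)\in A_0$. Every $\rho'\in\Uc$ has unbounded image, and the injective ones have non-discrete image. By Proposition~\ref{prop:generic}, almost every $\rho'\in\Uc$ has dense image. A redundant representation sends primitive elements arbitrarily close to $1$, so none lies in $\Uc$. This also proves Theorem~\ref{thm:higher}.

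\emph{Non-compact Archimedean groups.} Suppose first that $A\neq\SL_2(\R)$. Then $A$ receives a homomorphism with finite kernel from one of
$$\SL_3(\R),\qquad\Sp_4(\R),\qquad\SU(2,1),\qquad\SL_2(\C).$$
In higher rank this is \cite[Proposition I.1.6.2]{Mar}, and in rank one it is read off from the list of such groups. Each of the four contains a closed subgroup $S$ that is a finite cover of $\PGL_2(\R)=\operatorname{Isom}(\HH^2)$. Take $\SO(2,1)$ in the first and third, the matrices of determinant $\pm1$ in $\GL_2(\R)<\Sp_4(\R)$, and the preimage of $\PGL_2(\R)$ in $\SL_2(\C)$. If $A=\SL_2(\R)$ and $k$ is even, put $S=A$.

Glue the sides of a regular ideal $2k$-gon in pairs, matching midpoints, to get a hyperbolic surface with one cusp. Take it to be orientable when $A=\SL_2(\R)$. The side pairings are a basis of its fundamental group $F_k$, and the holonomy lifts to $\rho:F_k\to S$. The Whitehead graph of the peripheral word $w$ is a cycle through all $2k$ letters, so $w^2\notin\Lc$.

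Minsky's theorem \cite[Theorem 4.1]{Min} says that a discrete, faithful, geometrically finite representation in $\PSL_2(\C)$ with a single cusp $w$ is primitive stable if some power of $w$ is not in $\Lc$. So the words of $\Lc$ are uniformly quasi-geodesic in $\HH^2$. Fix $o\in\HH^2$ and put $\ell(u)=d(o,\rho(u)o)$. By the Morse lemma there is $C$ such that
$$\ell(u)\ge|u|/C-C,\qquad\ell(uu')\ge\ell(u)+\ell(u')-C\qquad(uu'\in\Lc).$$
Let $\pi$ be an exterior power of the adjoint representation of the real Lie group $A$ in which the hyperbolic one-parameter subgroups of $S$ have a simple top eigenvalue. By the Cartan decomposition of $S$, there are $N,N'>0$ such that $\|\pi\rho(u)\|$ is comparable to $e^{N\ell(u)}$ and $\gap(\pi\rho(u))=O(e^{-N'\ell(u)})$. So $\pi\rho$ is dominated along $\Lc$, and Lemma~\ref{lem:open} provides a neighbourhood of $\rho$ in $\Hom(F_k,A)$.

Now glue in the same way the regular $2k$-gon with angle sum $2\pi/n$. For large $n$ this gives a representation $\rho_1$ in that neighbourhood with $\rho_1(w^m)=1$ for some $m>0$. Let $\Uc$ consist of the $\rho'$ in the neighbourhood that send both $w^m$ and $x_1w^mx_1^{-1}$ into an open Zassenhaus neighbourhood of $1$. These two words generate a non-abelian free group, so the injective members of $\Uc$ are not discrete. By Proposition~\ref{prop:generic}, almost every $\rho'\in\Uc$ has dense image. Theorem~\ref{thm:main} is proved. \qed

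\end{document}
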